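# The Crocco Angle as the Stability Threshold for Attached Transonic Shocks in Steady Euler Flow past Three-Dimensional Wedges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the weak transonic shock attached to a three-dimensional wedge for the steady full Euler equations. In potential flow, and in planar Euler flow, this shock is known to be stable for all wedge angles between the sonic and detachment angles. We prove that in three-dimensional Euler flow the threshold is the Crocco angle, which lies strictly between these two. Below the Crocco angle, the problem on a wedge of finite chord has a locally unique attached solution for all small perturbations of the edge, the surface and the incoming flow, and this solution is a Lipschitz function of the data. Above the Crocco angle, an arbitrarily small smooth bending of the wedge produces a flow at which Lipschitz dependence fails, even with an arbitrary loss of derivatives and under any downstream condition. The cause is a centrifugal instability of the singular entropy layer issuing from the edge. We also show that, on an infinite wedge, Lipschitz dependence fails at every angle.

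## 1. Introduction

The subject of this paper is the structural stability of the transonic shock attached to a three-dimensional wedge, when the gas obeys the full Euler equations.

A uniform supersonic stream can be turned by a flat wedge through two different plane shocks, as long as the wedge angle $\theta_{\rm w}$ is below the detachment angle $\theta_{\rm d}$. Prandtl [26] conjectured that the weaker one is the stable one; see also Courant–Friedrichs [10, §123]. The flow behind the weak shock is subsonic when $\theta_{\rm w}$ exceeds the sonic angle $\theta_{\rm s}$. We consider this range, $\theta_{\rm s}<\theta_{\rm w}<\theta_{\rm d}$.

In two dimensions, the weak transonic shock is stable throughout this range for the full Euler equations, by Fang [15] and Chen–Chen–Feldman [2, 3]. In three dimensions, the known stability results are for potential flow. Chen–Fang [5] treated perturbations away from the edge, and Chen–Chen–Xiang [4] allowed perturbations up to the edge. Li–Xu–Yin [21] showed that the problem for the strong shock is overdetermined. We refer to [6, 8] for the supersonic case and a survey, and to [14, 20] for recent work on bow shocks and sonic shocks.

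Potential flow discards the entropy and vorticity which every curved shock creates. To our knowledge, no nonlinear stability theorem has been available for a transonic shock attached to a three-dimensional wedge when these are retained. The results above suggest that stability should hold up to $\theta_{\rm d}$. We show that it does not, and we find the correct threshold.

There is a unique angle $\theta_{\rm C}\in(\theta_{\rm s},\theta_{\rm d})$ at which the streamlines behind a curved planar shock have zero curvature. It goes back to Crocco [11], and its relation to the singularity of planar flows at the tip is discussed by Busemann [1] and Guderley [18]. For an unswept background shock we prove the following.

* If $\theta_{\rm s}<\theta_{\rm w}<\theta_{\rm C}$, the three-dimensional problem on a wedge of finite chord is well posed. No symmetry, decay or compatibility condition is imposed on the data.
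* If $\theta_{\rm C}<\theta_{\rm w}<\theta_{\rm d}$, there are solutions arbitrarily close to the plane shock whose response to incoming perturbations of spanwise wave number $k$ exceeds every power of $k$.
* On an infinite wedge, at every angle, there are solutions arbitrarily close to the plane shock whose response is unbounded for each $k$.

For the first result we use streamline coordinates, with a target space that records the transport of streamwise vorticity. The Euler operator then becomes a $C^1$ map with no loss of derivatives, in the spirit of Ebin–Marsden [12]. The linearized pressure solves an elliptic equation which is coupled on the shock to second derivatives of the front. Such couplings are known from transonic shocks in ducts and shells [7, 9, 23]. We do not have the comparison principle used in [4]. We replace it by an energy identity whose edge terms have a favorable sign, and combine this with Simon's scaling method [27].

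For the second result we construct a planar flow whose stagnation pressure varies like $h^\alpha$ at distance $h$ from the wedge, with $\alpha<1$. Over a concave part of the wedge, this layer has a centrifugal instability of Görtler type [17], with spatial growth rate of order $h^{-(1-\alpha)/2}$. We detect it by a short-wave analysis in a thin stream tube, related to the method of Lifschitz–Hameiri [22]. As in Guo–Tice [19], ill-posedness means the failure of every Lipschitz estimate with finite loss of derivatives. The third result combines the substitution principle of Munk–Prim [24] with the lift-up effect of Ellingsen–Palm [13].

The problem and the theorems are stated in §2. In §3 we pass to a fixed domain and state the linear theorem, which is proved in §4. Nonlinear stability follows in §5. The singular planar flow is constructed in §6, and the instability results are proved in §7.

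## 2. Mathematical Formulation and Main Theorems

### 2.1. Wedge surfaces and the full Euler equations

Let $U=(u,p,\rho)$ be the velocity, pressure and density of a polytropic gas with exponent $\gamma>1$. The equations are
$$
\operatorname{div}(\rho u)=0,\qquad \operatorname{div}(\rho u\otimes u)+\nabla p=0,\qquad \operatorname{div}(\rho uB)=0, \tag{2.1}
$$
or briefly $\sum_i\partial_{x_i}\mathsf F_i(U)=0$. We write
$$
B=\frac{|u|^2}2+\frac{\gamma p}{(\gamma-1)\rho},\quad S=\frac p{\rho^\gamma},\quad c^2=\frac{\gamma p}\rho,\quad M=\frac{|u|}c,\quad v=(v_2,v_3)=\frac{(u_2,u_3)}{u_1}.
$$
The stagnation pressure $P=p(1+\frac{\gamma-1}2M^2)^{\gamma/(\gamma-1)}$ is a function of $S$ and $B$. These three quantities are constant along streamlines of a $C^1$ flow.

The wedge surface is $\{x_2=w(x_1,x_3),\ e(x_3)\le x_1\le L\}$, with edge at $x_1=e(x_3)$. By scaling, it suffices to consider the chords $L=1$ and $L=\infty$.

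### 2.2. Shock solutions and the Crocco angle

Suppose that $u^-\cdot\nu>c^-|\nu|$. The Rankine–Hugoniot conditions across a surface with normal $\nu$ then have exactly one solution other than $U^-$, which we denote by $\mathcal R(U^-,\nu)$. It is smooth in $(U^-,\nu)$, satisfies the entropy condition, and has $0<u\cdot\nu<c|\nu|$.

**Definition 2.1.** An *attached solution* with incoming flow $U^-$ is a pair $(U,s)$ with the following properties:

1. $s(x_1,x_3)$ is $C^1$, with $s=w$ for $x_1=e(x_3)$ and $s>w$ for $x_1>e(x_3)$.
2. $U$ is a weak solution of (2.1) in $D=\{e<x_1<L,\ w<x_2<s\}$, continuous on $\overline D$.
3. $U=\mathcal R(U^-,(s_{x_1},-1,s_{x_3}))$ on $x_2=s$, and $u\cdot(w_{x_1},-1,w_{x_3})=0$ on $x_2=w$.

The *background solution* has $e=w=0$, $s=\sigma x_1$, and constant states $U_0^\pm$. We choose units so that
$$
u_0^+=(1,0,0),\quad \rho_0^+=1,\quad p_0^+=p_0,\qquad u_0^-=(u_1^-,-b,0),\quad b=u_1^-\tan\theta_{\rm w}>0 .
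$$
If the shock is moved to $x_2=\sigma x_1+\psi$ with $U_0^-$ fixed, the first variation of the state behind it satisfies
$$
\dot p=a\,\psi_{x_1},\qquad \dot v_2=\kappa\dot p,\qquad \dot v_3=-b\,\psi_{x_3}. \tag{2.2}
$$
Here $a>0$, and $\kappa$ is the derivative of the deflection angle with respect to the pressure along the shock polar. The last relation holds because the velocity jump is normal to the shock and equals $-b(\sigma,-1,0)$ in the background.

Throughout, the background is weak and transonic: $\kappa>0$ and $M_0^+<1$. Put
$$
\beta=\sqrt{1-(M_0^+)^2},\qquad \omega=\arctan(\beta\sigma),\qquad \tau=\arctan(\kappa/\beta),\qquad \alpha=\tau/\omega . \tag{2.3}
$$
For planar perturbations, $\beta\dot p+i\dot v_2$ is holomorphic in $x_1+i\beta x_2$. The function $(x_1+i\beta x_2)^\alpha$ satisfies the homogeneous conditions on the wedge and the shock, so $\alpha$ is the singular exponent at the edge.

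**Lemma 2.1.** *Fix $\gamma>1$ and the upstream Mach number $M_->1$. There is $\theta_{\rm C}\in(\theta_{\rm s},\theta_{\rm d})$ such that $\alpha>1$ for $\theta_{\rm s}<\theta_{\rm w}<\theta_{\rm C}$, and $0<\alpha<1$ for $\theta_{\rm C}<\theta_{\rm w}<\theta_{\rm d}$.*

*Proof.* Let $\phi$ be the angle between the shock and the incoming flow, and let $\mu=\frac{\gamma-1}{\gamma+1}$. The ratio
$$
r=\rho^-/\rho^+=\mu+(1-\mu)(M_-\sin\phi)^{-2}
$$
ranges over $(r_0,1)$, where $r_0>\mu$ corresponds to the normal shock. With $u_n^\pm$ and $u_t$ the normal and tangential velocities, we have $\sigma=u_n^+/u_t=r\tan\phi$ and $\theta_{\rm w}=\phi-\arctan\sigma$. Along the polar,
$$
du_n^-=u_t\,d\phi,\quad du_t=-u_n^-d\phi,\quad du_n^+=(2\mu-r)\,du_n^-,\quad dp^+=2(1-\mu)\rho^-u_n^-du_n^- .
$$
Also $(u_n^+/c^+)^2=(1-\mu)r/(1-\mu r)$. With $\Sigma=\sigma^2(1-r)/r$, this gives
$$
\kappa=\frac{1-2\mu+r-\Sigma}{2(1-\mu)\sigma},\qquad \sigma\beta^2=\frac{r(\Sigma-1+\mu)}{(1-\mu r)\sigma}.
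$$
Thus $\beta=0$, $\kappa=\sigma\beta^2$ and $\kappa=0$ hold when $\sigma^2/r$ equals, respectively,
$$
\frac{1-\mu}{1-r}\ <\ \frac{1-\mu}{1-r}+\frac{r-\mu}{1+(2-3\mu)r}\cdot\frac{1-\mu r}{1-r}\ <\ \frac{1-2\mu+r}{1-r}.
$$
These three functions increase with $r$ and tend to $\infty$ as $r\to1$. The function $\sigma^2/r=(1-\mu)M_-^{-2}r/(r-r_0)$ decreases from $\infty$. Hence each equality holds exactly once, in the stated order. Finally, $\alpha-1$ has the sign of $\kappa-\sigma\beta^2$, and $\theta_{\rm w}$ decreases with $r$ on the weak branch. ∎

For $\gamma=1.4$ and $M_-=2$, the sonic, Crocco and detachment points have shock angles of about $61.5^\circ$, $63.5^\circ$ and $64.7^\circ$. The corresponding wedge angles are about $22.71^\circ$, $22.93^\circ$ and $22.97^\circ$.

### 2.3. Free boundary problem and the main theorems

On a finite chord, the subsonic flow needs one scalar condition at the exit. We prescribe the rate of expansion of the stream tubes. For planar flow, this amounts to prescribing the exit flow angle.

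**Problem 2.1 (Free Boundary Problem).** Given $d=(e,w,U^--U_0^-,g)$, find an attached solution with $L=1$ such that
$$
\partial_{x_2}v_2+\partial_{x_3}v_3=g(x_2,x_3)\qquad\text{on }x_1=1. \tag{2.4}
$$

The incoming flow solves (2.1) ahead of the shock. We regard all data as extended to the whole space, and let $\|d\|$ be the sum of their $C^5$ norms. All norms are uniform in $x_3\in\mathbb R$.

To measure instability we use a special family of incoming flows. Call $\bar U^-$ *parallel* if it solves (2.1) with constant pressure and with velocity parallel to $u_0^-$. Multiplying its density by $1+\eta\cos kx_3$ gives another exact solution, denoted by $U^-_{k,\eta}$.

**Definition 2.2.** Let $(\bar U,\bar s)$ be an attached solution with parallel incoming flow. Continue $\bar U$ above its shock as a function independent of $x_2$. The *amplification factor* $K(k)\in[0,\infty]$ is the infimum of the numbers $K$ with the following property. For some sequence $\eta\downarrow0$, there are attached solutions $(U_\eta,s_\eta)$ on the same wedge, with incoming flows $U^-_{k,\eta}$, such that
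$$
\sup_{D_\eta}|U_\eta-\bar U|+\sup\frac{|s_\eta-\bar s|}{1+|x_1|}\le K\eta .
$$
No condition at the exit or at infinity is imposed on $U_\eta$.

**Theorem 2.1 (Main Theorem).**

(i) *Let $\theta_{\rm s}<\theta_{\rm w}<\theta_{\rm C}$ and*
$$
0<\delta<\min\Big\{1,\ \alpha-1,\ \frac{\omega}{\pi/2-\omega}\Big\}. \tag{2.5}
$$
*There are $\varepsilon_0,\varepsilon_1,C>0$ such that, if $\|d\|<\varepsilon_0$, Problem 2.1 has a solution with*
$$
\|U-U_0^+\|_{C^{1,\delta}(\overline D)}+\|s-\sigma x_1\|_{C^{2,\delta}}\le C\|d\|. \tag{2.6}
$$
*It is the only solution for which the left side of (2.6) is at most $\varepsilon_1$. The solutions for two such data satisfy*
$$
|U(x)-\tilde U(\tilde x)|+|s(x_1,x_3)-\tilde s(\tilde x_1,\tilde x_3)|\le C\big(\|d-\tilde d\|+|x-\tilde x|\big) \tag{2.7}
$$
*for $x\in D$ and $\tilde x\in\tilde D$. In particular, $K(k)\le C(1+k^5)$ whenever the incoming flow is parallel.*

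(ii) *Let $\theta_{\rm C}<\theta_{\rm w}<\theta_{\rm d}$. There is a smooth function $w_*(x_1)$ with the following property. For every small $\varepsilon>0$, Problem 2.1 with $d=(0,\varepsilon w_*,0,0)$ has a solution $(\bar U,\bar s)$, independent of $x_3$, such that*
$$
\|\bar U-U_0^+\|_{C^{\alpha/2}}+\|\bar s-\sigma x_1\|_{C^{1,\alpha/2}}\le C\varepsilon
$$
*and*
$$
\lim_{k\to\infty}k^{-N}K(k)=\infty\qquad\text{for every }N .
$$

**Theorem 2.2 (Infinite wedges).** *Let $\theta_{\rm s}<\theta_{\rm w}<\theta_{\rm d}$, $L=\infty$ and $e=w=0$. There are smooth attached solutions with parallel incoming flow, arbitrarily close to the background in any $C^N$ norm, such that $K(k)=\infty$ for every $k>0$.*

**Remark 2.1.** For $k\ge1$ we have $\|U^-_{k,\eta}-\bar U^-\|_{C^N}\le C\eta k^N$. Thus, at the solution in (ii), no choice of solutions is Lipschitz from $C^N$ to $C^0$, for any $N$. The mechanism needs both an entropy layer and a third dimension. It therefore does not appear in [2, 3, 4, 5].

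**Remark 2.2.** Theorem 2.2 shows that the finite chord is necessary for (2.7). The two negative results concern dependence on the data, and do not assert that perturbed solutions fail to exist. Part (i) includes small sweep, since $U^-$ may have a third velocity component. We do not treat large sweep or the angle $\theta_{\rm w}=\theta_{\rm C}$.

## 3. Mathematical Reformulation

### 3.1. Streamline coordinates

Let $\Delta=\{0<y_2<\sigma y_1,\ y_1<1\}$ and $\Omega=\Delta\times\mathbb R$. The faces of $\Omega$ are
$$
\Gamma_{\rm w}=\{y_2=0\},\qquad \Gamma_{\rm s}=\{y_2=\sigma y_1\},\qquad \Gamma_{\rm e}=\{y_1=1\}.
$$
Its edges are $\mathcal E_0=\Gamma_{\rm w}\cap\Gamma_{\rm s}$, $\mathcal E_1=\Gamma_{\rm w}\cap\Gamma_{\rm e}$ and $\mathcal E_2=\Gamma_{\rm s}\cap\Gamma_{\rm e}$.

We parametrize $\Gamma_{\rm s}$ by $(y_1,y_3)$, so that $T=\partial_1+\sigma\partial_2$ is the derivative in $y_1$ along it. Write $\nabla'=(\partial_2,\partial_3)$, $\operatorname{curl}'F=\partial_2F_3-\partial_3F_2$, and
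$$
f^\sharp(y)=f(y_2/\sigma,y_2,y_3),\qquad If(y)=\int_{y_2/\sigma}^{y_1}f(t,y_2,y_3)\,dt .
$$
Both operators are bounded on $C^\delta$ and on $C^{1,\delta}$.

The unknown is
$$
(p-p_0,v,\psi)\in\mathcal X:=C^{1,\delta}(\overline\Omega)^3\times C^{2,\delta}(\Gamma_{\rm s}).
$$
With $J=1-e(y_3)$, define $\Phi=(\Phi_1,\Phi')$ by
$$
\Phi_1=y_1+(1-y_1)e(y_3),\qquad \Phi'=(y_2+\psi^\sharp,\ y_3)+J\,Iv . \tag{3.1}
$$
Then $\partial_1\Phi=J(1,v)$, so both $\nabla\Phi$ and $\nabla\partial_1\Phi$ are in $C^\delta$.

On $\Gamma_{\rm s}$ we have $\Phi=(\Phi_1,\sigma y_1+\psi,y_3)$. This parametrizes a $C^{2,\delta}$ graph $x_2=s(x_1,x_3)$. Put
$$
U^{\rm s}=\mathcal R(U^-\circ\Phi,\ T\Phi\times\partial_3\Phi)\in C^{1,\delta}(\Gamma_{\rm s}).
$$
Finally, define $\rho$ and $u=u_1(1,v)$ in $\Omega$, with $u_1>0$, by
$$
S=S(U^{\rm s})^\sharp,\qquad B=B(U^{\rm s})^\sharp . \tag{3.2}
$$

### 3.2. The nonlinear map and its linearization

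The momentum equation will take values in the Banach space
$$
\mathcal F=\{F\in C^\delta(\overline\Omega)^2:\ \operatorname{curl}'IF\in C^\delta(\overline\Omega)\},\qquad \|F\|_{\mathcal F}=\|F\|_{C^\delta}+\|\operatorname{curl}'IF\|_{C^\delta}.
$$

**Lemma 3.1.** *We have*
$$
\|f\nabla'\varphi\|_{\mathcal F}\le C\|f\|_{C^{1,\delta}}\|\nabla\varphi\|_{C^\delta},\qquad 
\|\partial_1f\,\nabla'\varphi\|_{\mathcal F}\le C\|f\|_{C^{1,\delta}}\|(\nabla\varphi,\nabla\partial_1\varphi)\|_{C^\delta}.
$$

*Proof.* For smooth $F$, $\operatorname{curl}'IF=I\operatorname{curl}'F-\sigma^{-1}F_3^\sharp$. Write $\{f,\varphi\}=\partial_2f\,\partial_3\varphi-\partial_3f\,\partial_2\varphi$. For smooth $f$ and $\varphi$ we obtain
$$
\begin{aligned}
\operatorname{curl}'I(f\nabla'\varphi)&=I\{f,\varphi\}-\sigma^{-1}(f\partial_3\varphi)^\sharp,\\
\operatorname{curl}'I(\partial_1f\,\nabla'\varphi)&=\{f,\varphi\}-\{f,\varphi\}^\sharp-I\{f,\partial_1\varphi\}-\sigma^{-1}(\partial_1f\,\partial_3\varphi)^\sharp .
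\end{aligned}
$$
Since $\Omega$ is convex, these identities extend to the stated classes by dilation about an interior point and mollification. ∎

Define a map $\mathscr T(p-p_0,v,\psi;d)$ with components
$$
\begin{aligned}
&\textstyle\sum_i\partial_1u_i\,\nabla'\Phi_i+\dfrac J{\rho u_1}\nabla'p&&\in\mathcal F,\\
&\partial_1(\rho u_1\det\nabla\Phi)&&\in C^\delta(\overline\Omega),\\
&v_2-w_{x_1}(\Phi_1,\Phi_3)-v_3w_{x_3}(\Phi_1,\Phi_3)&&\in C^{1,\delta}(\Gamma_{\rm w}),\\
&\partial_1\log(\rho u_1)+Jg(\Phi')&&\in C^\delta(\Gamma_{\rm e}),\\
&(p-p^{\rm s},\ v-v^{\rm s})&&\in C^{1,\delta}(\Gamma_{\rm s})^3,\\
&\psi-w(e(y_3),y_3)&&\in C^{2,\delta}(\mathcal E_0).
\end{aligned} \tag{3.3}
$$
Let $\mathcal Y$ be the product of these spaces. Composition is a $C^1$ map from $C^{n+3}\times C^{n,\delta}$ to $C^{n,\delta}$. Together with Lemma 3.1, this shows that $\mathscr T$ is $C^1$ near the origin, with values in $\mathcal Y$. Also $\mathscr T(0;0)=0$.

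By (3.2), the variations of $S$ and $B$ are independent of $y_1$. Hence the variation of $\partial_1(\rho u_1)$ is $-\beta^2\partial_1\dot p$. We use (2.2), drop the dots, and make an invertible recombination of the boundary components. The derivative of $\mathscr T$ in $\mathcal X$ at the origin then gives the following problem.

**Problem 3.1 (Linearized Problem).** Find $(p,v,\psi)\in\mathcal X$ such that
$$
\begin{aligned}
&\partial_1v+\nabla'p=F,\qquad \nabla'\!\cdot v-\beta^2\partial_1p=G&&\text{in }\Omega,\\
&p-aT\psi=g_1,\quad v_2-\kappa p=g_2,\quad v_3+b\,\partial_3\psi=g_3&&\text{on }\Gamma_{\rm s},\\
&v_2|_{\Gamma_{\rm w}}=g_{\rm w},\qquad \partial_1p|_{\Gamma_{\rm e}}=g_{\rm e},\qquad \psi|_{\mathcal E_0}=g_0 .
\end{aligned} \tag{3.4}
$$

**Theorem 3.1.** *Let $\alpha>1$ and let $\delta$ satisfy (2.5). Then (3.4) defines an isomorphism of $\mathcal X$ onto $\mathcal Y$.*

## 4. Linear Stability: Proof of Theorem 3.1

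Let $\mathcal L=\beta^2\partial_1^2+\partial_2^2+\partial_3^2$. Its outer conormal derivative $\partial_N$ is $-\partial_2$ on $\Gamma_{\rm w}$, $\beta^2\partial_1$ on $\Gamma_{\rm e}$, and $\partial_2-\sigma\beta^2\partial_1$ on $\Gamma_{\rm s}$. The homogeneous problem for the pressure and the front is
$$
\begin{aligned}
&\mathcal Lp=0,\qquad \partial_Np=0\ \text{ on }\Gamma_{\rm w}\cup\Gamma_{\rm e},\qquad p=\psi=0\ \text{ on }\mathcal E_0,\\
&\partial_Np+\kappa Tp=\sigma b\,\partial_3^2\psi,\qquad p=aT\psi\qquad\text{on }\Gamma_{\rm s}.
\end{aligned} \tag{4.1}
$$
We also use its *Dirichlet version*, in which $\psi$ is absent and $p=0$ on $\Gamma_{\rm s}$.

In the variable $z=y_1+i\beta y_2$, the triangle $\Delta$ has vertices $z_0=0$, $z_1$, $z_2$, corresponding to $\mathcal E_0,\mathcal E_1,\mathcal E_2$. Its angles are $\omega_0=\omega$, $\omega_1=\pi/2$ and $\omega_2=\pi/2-\omega$.

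Suppose that $p$ solves (4.1) with $\partial_3p=\partial_3^2\psi=0$. Then $\partial_zp$ is holomorphic. Its argument modulo $\pi$ is $0$ on $\Gamma_{\rm w}$, $\pi/2$ on $\Gamma_{\rm e}$ and $\tau-\omega$ on $\Gamma_{\rm s}$. The last value follows from
$$
\partial_N+\kappa T=(\kappa-\sigma\beta^2)\partial_1+(1+\kappa\sigma)\partial_2 .
$$
The powers of $z-z_l$ compatible with these conditions have exponents in $\lambda_l+(\pi/\omega_l)\mathbb Z$, where
$$
(\lambda_0,\lambda_1,\lambda_2)=\Big(\alpha-1,\ -1,\ \frac{\pi-\tau}{\omega_2}-1\Big). \tag{4.2}
$$
For the Dirichlet version, replace $\tau$ by $\pi/2$, also in $\alpha=\tau/\omega$. In both cases, (2.5) ensures that no exponent lies in $[0,\delta]$.

**Lemma 4.1.** *Let $\mathcal C$ be $\Delta$ or one of its tangent cones: a plane, a half-plane or a sector. Let $(p,\psi)\in C^1\times C^2$ solve (4.1), or its Dirichlet version, in $\overline{\mathcal C}\times\mathbb R$. Conditions on absent faces and edges are omitted. Then $(p,\psi)=0$ in each of the following cases:*

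(a) *$\mathcal C=\Delta$, and $(p,\psi)$ is bounded in $C^1\times C^2$;*

(b) *$\mathcal C$ is a cone with vertex $0$, $|\nabla^np|\le C|y|^{1+\delta-n}$ for $n\le1$, and $|\nabla^n\psi|\le C|y|^{2+\delta-n}$ for $n\le2$.*

*Proof.* We divide the proof into two steps.

**1.** We show that $p$ and $\psi$ are polynomials in $y_3$. Convolve them in $y_3$ with a real Schwartz function whose Fourier transform has compact support in $\mathbb R\setminus\{0\}$. The resulting pair, again called $(p,\psi)$, solves the same problem. It suffices to prove that it vanishes.

Let $\Lambda=(1+\epsilon^2|y|^2)^{-10}$ with $0<\epsilon\le1$, so that $|\nabla\Lambda|\le C\epsilon\Lambda$. Each of $p,\psi$ is the convolution of its $y_3$-derivative with a Schwartz function. Hence, on every line parallel to the edges,
$$
\int\Lambda p^2dy_3\le C\int\Lambda(\partial_3p)^2dy_3,\qquad \int\Lambda\psi^2dy_3\le C\int\Lambda(\partial_3\psi)^2dy_3, \tag{4.3}
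$$
with $C$ independent of $\epsilon$. Define
$$
E_1=\int_{\mathcal C\times\mathbb R}\Lambda|\nabla p|^2,\qquad E_2=\int_{\mathcal E_2}\Lambda\big(p^2+(\partial_3\psi)^2\big),\qquad E_3=\int_{\Gamma_{\rm s}}\Lambda(\partial_3\psi)^2 .
$$
The trace inequality and (4.3) give $\int_{\Gamma_{\rm s}}\Lambda p^2\le CE_1$.

The conditions on $\Gamma_{\rm s}$ yield the identity
$$
p\,\partial_Np=-\tfrac12T\big(\kappa p^2+\sigma ab(\partial_3\psi)^2\big)+\sigma b\,\partial_3(p\,\partial_3\psi). \tag{4.4}
$$
Test $\mathcal Lp=0$ with $\Lambda p$ and integrate (4.4) by parts. The term on $\mathcal E_0$ vanishes. The term on $\mathcal E_2$ has the favorable sign, since $\kappa,a,b>0$. Therefore
$$
E_1+E_2\le C\epsilon(E_1+E_3). \tag{4.5}
$$

Next, test the equation with $\Lambda\psi(y_1,y_3)e^{y_2-\sigma y_1}$. By (4.3) and $aT\psi=p$, the volume integral is at most $CE_1^{1/2}(E_1+E_3)^{1/2}$ in absolute value. The boundary integral equals
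$$
-\sigma bE_3-\sigma b\int_{\Gamma_{\rm s}}\psi\,\partial_3\Lambda\,\partial_3\psi-\kappa\int_{\mathcal E_2}\Lambda\psi p+\kappa\int_{\Gamma_{\rm s}}p\,T(\Lambda\psi).
$$
Thus $E_3\le C(E_1+E_2)$ for small $\epsilon$. With (4.5), this gives $E_1=E_3=0$, and then $p=\psi=0$ by (4.3). In the Dirichlet version there are no boundary terms, and $E_1\le C\epsilon E_1$ follows at once.

**2.** In case (a), the pair is independent of $y_3$. Testing with $p$ on $\Delta$ and using (4.4) gives $\nabla p=0$. The boundary conditions then give $p=\psi=0$.

In case (b), $\nabla p$ and $\nabla^2\psi$ are independent of $y_3$, because $\delta<1$. Thus $\partial_3p$ and $\partial_3\nabla\psi$ are constant, and they vanish at the origin. Hence $\partial_zp$ is holomorphic in $\mathcal C$, with $|\partial_zp|\le C|z|^\delta$.

In a sector, Schwarz reflection in the variable $z^{\pi/\omega_l}$ expands $\partial_zp$ in a Laurent series with the exponents listed above. In a plane or half-plane the exponents are integers. The bound holds for all $0<|z|<\infty$, and no exponent equals $\delta$. So all coefficients vanish, and $p=\psi=0$. ∎

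**Lemma 4.2.** *If $(p,\psi)\in C^{1,\delta}(\overline\Omega)\times C^{2,\delta}(\Gamma_{\rm s})$ and $\mathcal Lp=\operatorname{div}H$, then*
$$
\begin{aligned}
\|p\|_{C^{1,\delta}}+\|\psi\|_{C^{2,\delta}}\le C\big(&\|H\|_{C^\delta}+\|\partial_Np\|_{C^\delta(\Gamma_{\rm w})}+\|\partial_Np\|_{C^\delta(\Gamma_{\rm e})}\\
&+\|\partial_Np+\kappa Tp-\sigma b\,\partial_3^2\psi\|_{C^\delta(\Gamma_{\rm s})}+\|p-aT\psi\|_{C^{1,\delta}(\Gamma_{\rm s})}\\
&+\|p\|_{C^{1,\delta}(\mathcal E_0)}+\|\psi\|_{C^{2,\delta}(\mathcal E_0)}\big).
\end{aligned}
$$
*The norm $\|p\|_{C^{1,\delta}}$ is also bounded by the first three terms together with $C\|p\|_{C^{1,\delta}(\Gamma_{\rm s})}$.*

*Proof.* Suppose that the first estimate fails. Take a sequence $(p_n,\psi_n)$ for which the left side is $1$ and the terms on the right tend to zero. Translation in $y_3$, the Arzelà–Ascoli theorem and Lemma 4.1(a) give $\|p_n\|_{C^1}+\|\psi_n\|_{C^2}\to0$. Hence there are pairs of points, at distance $d_n\to0$, at which the Hölder quotient of $\nabla p_n$ or $\nabla^2\psi_n$ is bounded below.

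After passing to a subsequence, choose a center $\hat y_n$ within distance $O(d_n)$ of these points. Choose it on an edge if possible, and otherwise on a face if possible. Subtract from $p_n$ and $\psi_n$ their Taylor polynomials at $\hat y_n$, of degrees one and two respectively. Rescale lengths by $d_n$, and divide by $d_n^{1+\delta}$ and $d_n^{2+\delta}$. If $\hat y_n\notin\Gamma_{\rm s}$, discard $\psi_n$.

The rescaled functions have Hölder seminorms at most one. They solve the same equations, with each datum replaced by its rescaled Taylor remainder. These remainders tend to zero locally uniformly. A subsequence therefore converges locally in $C^1\times C^2$ to a nonzero solution as in Lemma 4.1(b), which is a contradiction.

The second estimate follows in the same way from the Dirichlet version. ∎

For existence we use classical facts on the Riemann–Hilbert problem. We say that a function has *order* $\mu$ at $z_l$ if
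$$
\sup|f|+r^\delta[f]_{C^\delta}\le Cr^\mu\qquad\text{on }\{r/2\le|z-z_l|\le r\}
$$
for all small $r$. Order $\delta$ means that $f$ is $C^\delta$ near $z_l$ and vanishes there. Let $\zeta$ map $\Delta$ conformally onto the upper half-plane, sending an interior point of the exit side to $\infty$.

**(R1)** If $\sum\lambda_l\omega_l=0$, let $X$ be the constant multiple of $\prod_l(\zeta-\zeta(z_l))^{\lambda_l\omega_l/\pi}$, with factor of modulus one, which is positive on $\Gamma_{\rm w}$. It is regular and nonzero away from the vertices, and $X^{\pm1}$ has order $\pm\lambda_l$ at $z_l$. Its argument is $\lambda_0\omega$ on $\Gamma_{\rm s}$ and $-\lambda_1\pi/2$ on $\Gamma_{\rm e}$.

**(R2)** Let $\varphi$ be real on $\partial\Delta$ and $C^\delta$ away from the vertices. Suppose that it has order $\mu_l$ at $z_l$, where $0<|\mu_l|<\pi/\omega_l$. The Schwarz integral gives a holomorphic $H$ with $\operatorname{Im}H=\varphi$ on $\partial\Delta$, which is $C^\delta$ away from the vertices. If $\mu_l<0$, then $H$ has order $\mu_l$ at $z_l$. If $\mu_l>0$, then $H(z_l)$ is real and $H-H(z_l)$ has order $\mu_l$. All bounds are linear in those for $\varphi$.

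In the variable $\zeta$, (R2) is the estimate for a Cauchy integral whose density has a power weight with exponent in $(-1,1)\setminus\{0\}$; see [25].

**Lemma 4.3.** *Let $F_2,G,g_{\rm e}\in C^\delta$ and $g_{\rm w},g_2\in C^{1,\delta}$. The planar problem*
$$
\partial_1v_2+\partial_2p=F_2,\qquad \partial_2v_2-\beta^2\partial_1p=G\qquad\text{in }\Delta,
$$
$$
v_2|_{\Gamma_{\rm w}}=g_{\rm w},\qquad (v_2-\kappa p)|_{\Gamma_{\rm s}}=g_2,\qquad \partial_1p|_{\Gamma_{\rm e}}=g_{\rm e}
$$
*has a unique solution in $C^{1,\delta}(\overline\Delta)$.*

*Proof.* The equations prescribe $\partial_{\bar z}W$, where $W=\beta p+iv_2$. After subtracting a Cauchy transform of class $C^{1,\delta}$, we may take $W$ to be holomorphic. Differentiate the conditions on $\Gamma_{\rm w}$ and $\Gamma_{\rm s}$. Then $\operatorname{Im}(e^{-i\vartheta}W')$ is prescribed in $C^\delta$, with $\vartheta=0,\ \pi/2,\ \tau-\omega$ on the three sides. These angles are distinct modulo $\pi$. We may therefore subtract a polynomial to make the data vanish at the vertices.

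The exponents (4.2) satisfy $\sum\lambda_l\omega_l=0$, and the corresponding $X$ has $\arg X=\vartheta$. Apply (R2) to the data divided by $|X|$, with $\mu_l=\delta-\lambda_l$. By (2.5), these orders are in the required range, and $\mu_0,\mu_2<0<\mu_1$. Then $W'=X(H-H(z_1))$ has order $\delta$ at all three vertices.

Since $\kappa\ne0$, the complex constant of integration can be chosen so that the two undifferentiated conditions hold at $z_0$. For zero data, $p$ solves (4.1) with $\psi=a^{-1}\int_0^{y_1}p|_{\Gamma_{\rm s}}$. Uniqueness follows from Lemma 4.1(a). ∎

*Proof of Theorem 3.1.* We divide the proof into three steps.

**1. A priori estimate.** Let $(p,v,\psi)\in\mathcal X$ solve (3.4). Then $\mathcal Lp=\nabla'\!\cdot F-\partial_1G$. Moreover, $\partial_2p=F_2-\partial_1g_{\rm w}$ on $\Gamma_{\rm w}$, and $\kappa p=g_{\rm w}-g_2$ on $\mathcal E_0$. On $\Gamma_{\rm s}$, the equations give $\partial_Np=F_2+\sigma G-Tv_2-\sigma\partial_3v_3$. Hence
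$$
\partial_Np+\kappa Tp-\sigma b\,\partial_3^2\psi=F_2+\sigma G-Tg_2-\sigma\partial_3g_3 .
$$
Lemma 4.2 bounds $(p,\psi)$ by the $\mathcal Y$ norm of the data. The conditions on $\Gamma_{\rm s}$ then bound $v^\sharp$ in $C^{1,\delta}$.

From $v=v^\sharp+IF-I\nabla'p$ we obtain
$$
\varpi:=\operatorname{curl}'v=\operatorname{curl}'(v^\sharp)+\operatorname{curl}'IF+\sigma^{-1}(\partial_3p)^\sharp . \tag{4.6}
$$
This bounds $\varpi$ in $C^\delta$. Next,
$$
\mathcal Lv_3=\beta^2\partial_1F_3+\partial_2\varpi+\partial_3G,\qquad 
\partial_2v_3|_{\Gamma_{\rm w}}=\varpi+\partial_3g_{\rm w},\qquad \partial_1v_3|_{\Gamma_{\rm e}}=F_3-\partial_3p .
$$
The second estimate of Lemma 4.2 bounds $v_3$ in $C^{1,\delta}$. The equations and $\partial_3v_2=\partial_2v_3-\varpi$ then bound $\nabla v_2$ in $C^\delta$. Thus $\|(p,v,\psi)\|_{\mathcal X}$ is bounded by a constant times the norm of the data.

**2. A single Fourier mode.** Suppose that the complexified data are proportional to $e^{iky_3}$. We seek a solution of the same form. Given $p$, put
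$$
\psi=g_0+\frac1a\int_0^{y_1}(p|_{\Gamma_{\rm s}}-g_1),\qquad v_3=(g_3-ikb\psi)^\sharp+I(F_3-ikp).
$$
Here $IF_3\in C^{1,\delta}$, because $\partial_2IF_3=\operatorname{curl}'IF+ikIF_2$. Hence $p\mapsto v_3$ is a bounded affine map on $C^{1,\delta}(\overline\Delta)$, and it is compact into $C^\delta(\overline\Delta)$.

The remaining equations are those of Lemma 4.3, with $G$ replaced by $G-ikv_3$. They form a Fredholm problem of index zero. It is injective by Step 1, and hence solvable.

**3. General data.** Multiply the data by a wide cutoff $\chi(y_3)$, periodize, and take Fejér means. Since $\operatorname{curl}'I(\chi F)=\chi\operatorname{curl}'IF-\chi'IF_2$, we obtain trigonometric polynomials which are bounded in $\mathcal Y$ and converge locally uniformly to the data. Their solutions are bounded in $\mathcal X$ by Step 1. A subsequence converges locally to a solution of (3.4) in $\mathcal X$. ∎

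## 5. Nonlinear Stability: Proof of Theorem 2.1(i)

By Theorem 3.1 and the implicit function theorem, for small $d$ the equation $\mathscr T=0$ has a unique small solution in $\mathcal X$. This solution is a $C^1$ function of $d$. It remains to return to the physical variables.

**1. The domain.** The map $\Phi$ is $C^{1,\delta}$-close to the identity on a convex set. It is therefore a bi-Lipschitz $C^{1,\delta}$ diffeomorphism onto its image. The third and last components of (3.3) give $\Phi_2=w(\Phi_1,\Phi_3)$ on $\Gamma_{\rm w}$.

The function $\Phi_1-e(\Phi_3)$ is nonnegative on $\Gamma_{\rm s}$ and increasing in $y_1$. The three functions
$$
\Phi_2-w(\Phi_1,\Phi_3),\qquad s(\Phi_1,\Phi_3)-\Phi_2,\qquad 1-\Phi_1
$$
vanish on $\Gamma_{\rm w},\Gamma_{\rm s},\Gamma_{\rm e}$ respectively. They are $C^1$-close to $y_2$, $\sigma y_1-y_2$ and $1-y_1$, so they are positive in $\Omega$. Thus $\Phi(\Omega)$ is open and relatively closed in $D$, and $\Phi(\Omega)=D$.

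**2. The equations.** Transfer $U$ to $D$ by $\Phi$. Then $u\cdot\nabla_x=(u_1/J)\partial_1$, so $S$ and $B$ are constant along streamlines. By a change of variables, the second component of (3.3) is conservation of mass.

The first component says that $\rho u\cdot\nabla_xu+\nabla_xp$ is orthogonal to $\partial_2\Phi$ and $\partial_3\Phi$. Its product with $\partial_1\Phi$ is $\rho u\cdot\partial_1u+\partial_1p$, which vanishes because $\partial_1S=\partial_1B=0$. Hence (2.1) holds.

On the shock, $U$ and $U^{\rm s}$ have the same $p,v,S,B$, so they agree. Conservation of mass gives
$$
\partial_1\log(\rho u_1)=-J(\partial_{x_2}v_2+\partial_{x_3}v_3),
$$
so (2.4) holds. This proves existence and (2.6).

**3. Uniqueness and dependence on the data.** Consider any solution for which the left side of (2.6) is small. Its streamlines cross the shock transversally and cannot cross the wedge. Following them from the shock to the exit gives a map of the form (3.1), and hence a small zero of $\mathscr T$. This proves uniqueness.

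Finally, $\Phi$, $U\circ\Phi$ and $\psi$ are Lipschitz functions of $d$ in the maximum norm, and $\Phi^{-1}$ is uniformly Lipschitz. This gives (2.7). ∎

## 6. Planar Flows with a Singular Entropy Layer

In this section $0<\alpha<1$. We now take $\delta=\alpha/2$ and fix $\alpha'\in(\alpha,\min\{2\alpha,1\})$. The flow is planar, $e=0$, and we write $v=v_2$.

**Proposition 6.1.** *There is $f\in C_c^\infty(0,1)$ with*
$$
f=0\ \text{on }[0,\tfrac18],\qquad f'\ge0\ \text{on }[0,\tfrac12],\qquad f'>0\ \text{on }[\tfrac14,\tfrac12],
$$
*for which the following holds. Let $w_*(x_1)=\int_0^{x_1}f$. For small $\varepsilon>0$, Problem 2.1 with $d=(0,\varepsilon w_*,0,0)$ has a planar solution satisfying the norm bound in Theorem 2.1(ii). It is smooth away from the wedge and the exit, and equals $U_0^+$ at the tip. In streamline coordinates, for $y_1\le\frac12$,*
$$
|\nabla^n\bar U|\le C_ny_2^{-n}\quad(n\ge0), \tag{6.1}
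$$
$$
\bar P'(y_2)=A_*y_2^{\alpha-1}(1+o(1))\quad\text{as }y_2\to0,\qquad A_*>0, \tag{6.2}
$$
$$
|\partial_1\bar v-\varepsilon f'(y_1)|\le Cy_2\,y_1^{\alpha-2}. \tag{6.3}
$$

*Proof.* We divide the proof into four steps.

**1. Equations.** Along the polar of $U_0^-$, the state behind the shock and the shock slope $s'$ are smooth functions of the pressure. In particular $v=\mathcal V(p)$ there, with $\mathcal V'(p_0)=\kappa$. The mass flux $j=\rho(u_1s'-u_2)/\sigma$ is also such a function.

In $\Delta$, let $S$ and $j$ take their values at the pressure $p^\sharp$, and let $B$ be constant. As in §3, these determine $\rho$ and $u$ from $(p,v,p^\sharp)$. We solve the Lagrangian system (cf. [2])
$$
\partial_1\Big(\frac j{\rho u_1}\Big)=\partial_2v,\qquad \partial_1(ju_2)+\partial_2p=0, \tag{6.4}
$$
with $v=\varepsilon f$ on $\Gamma_{\rm w}$, $v=0$ on $\Gamma_{\rm e}$, and $v=\mathcal V(p)$ on $\Gamma_{\rm s}$.

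Given a solution, define $\Phi_2$ by $\nabla\Phi_2=(v,j/(\rho u_1))$ and $\Phi_2(0)=0$. Then $\Phi_2=\varepsilon w_*$ on $\Gamma_{\rm w}$ and $T\Phi_2=s'$ on $\Gamma_{\rm s}$. As in §5, the map $(y_1,\Phi_2)$ yields a solution of Problem 2.1.

We have
$$
\frac j{\rho u_1}=a_0(p^\sharp)+\beta^2(p-p_0)+\cdots,\qquad ju_2=v+\cdots,
$$
where $a_0$ is smooth and the omitted terms are quadratic in $(p-p_0,v,p^\sharp-p_0)$. Since $\partial_1p^\sharp=0$, the problem for $W=\beta(p-p_0)+iv$ is
$$
\partial_{\bar z}W=\partial_1\mathcal N,\qquad \operatorname{Im}W|_{\Gamma_{\rm w}}=\varepsilon f,\quad \operatorname{Im}W|_{\Gamma_{\rm e}}=0,\quad \operatorname{Im}(e^{-i\tau}W)|_{\Gamma_{\rm s}}=\mathcal N_{\rm s}. \tag{6.5}
$$
Here $\mathcal N$ and $\mathcal N_{\rm s}$ are smooth functions of $(W,W^\sharp)$ which vanish to second order at zero.

**2. The linear problem.** Let $\mathcal Z$ be the space of functions in $C^\delta(\overline\Delta)$ which have order $\alpha'$ at $0$ and for which
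$$
\sup_{z\in\Delta}|z|^{-\alpha}\|\cdot\|'_{C^{1,\delta}(B_z\cap\Delta)}<\infty . \tag{6.6}
$$
Here $B_z$ is the disc centered at $z$ whose radius is a small fixed multiple of $\min\{y_2,1-y_1\}$. The prime denotes the norm after rescaling $B_z$ to unit size. Put $\mathcal W=\mathbb Rz^\alpha\oplus\mathcal Z$.

Regard $\mathcal N,\mathcal N_{\rm s}\in\mathcal Z$ as given. We construct a bounded linear solution operator for (6.5) with values in $\mathcal W$.

Extend $\mathcal N$ to a compactly supported $C^\delta$ function of order $\alpha'$ at $0$, and let $\mathcal B$ be the Beurling transform. Then $W_0=\mathcal N+\mathcal B\mathcal N-(\mathcal B\mathcal N)(0)$ solves the differential equation and is $C^\delta$. It also has order $\alpha'$ at $0$. Indeed, at scale $r$, the part of $\mathcal N$ within distance $4r$ of $0$ is handled by the $C^\delta$ estimate for $\mathcal B$. The rest contributes at most $Cr\int_r^\infty t^{\alpha'-2}dt\le Cr^{\alpha'}$.

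Add to $W_0$ a polynomial vanishing at $0$, so that the remaining boundary data vanish at $z_1$ and $z_2$. Take $X$ from (R1) with exponents $(\alpha,0,-\tau/\omega_2)$. Its argument is $0$ on $\Gamma_{\rm w}\cup\Gamma_{\rm e}$ and $\tau$ on $\Gamma_{\rm s}$. The remaining data divided by $|X|$ have orders $(\alpha'-\alpha,\ \delta,\ \delta+\tau/\omega_2)$. Let $H$ be given by (R2), normalized by $H(z_2)=0$.

Then $W=W_0+XH$ solves (6.5). Near $0$ we have $X=X_0z^\alpha(1+O(|z|^{\pi/\omega}))$ with $X_0>0$. Hence $W-Az^\alpha$ is $C^\delta$ and has order $\alpha'$ at $0$, where $A=X_0H(0)$. The bound (6.6) follows from the local Schauder estimates, in the interior and at $\Gamma_{\rm s}$.

**3. Choice of $f$ and the fixed point.** If $\mathcal N=\mathcal N_{\rm s}=0$, then $A=\varepsilon A_1(f)$, where
$$
A_1(f)=\frac{X_0}\pi\int_{\zeta(\Gamma_{\rm w})}\frac f{|X|}\Big(\frac1{t-\zeta(z_0)}-\frac1{t-\zeta(z_2)}\Big)dt .
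$$
The kernel does not vanish. We may therefore prescribe $f$ on $[0,\frac12]$ as required, and choose it on $(\frac12,1)$ so that $A_1(f)<0$.

If $W\in\mathcal W$, then $W$ and $W^\sharp$ satisfy (6.6). Both have order $\alpha$ at $0$; for $W^\sharp$ this uses $\delta\le\alpha$. Since $\alpha'<2\alpha$, the map $W\mapsto(\mathcal N,\mathcal N_{\rm s})$ takes a ball of small radius $r$ in $\mathcal W$ into $\mathcal Z^2$, with Lipschitz constant $O(r)$. The contraction principle gives a solution with
$$
\|W\|_{\mathcal W}\le C\varepsilon,\qquad A=\varepsilon A_1(f)+O(\varepsilon^2)<0 .
$$

On $\Gamma_{\rm s}$ we have $\beta(p-p_0)=A|z|^\alpha\cos\tau+O(|z|^{\alpha'})$. Interpolation with (6.6) shows that the derivative of the remainder is $o(|z|^{\alpha-1})$. Along the polar, $B$ is constant and $dS/dp>0$, so $dP/dp<0$. This proves (6.2).

**4. Further regularity.** Expand (6.4) as a first-order elliptic system for $(p,v-\mathcal V(p))$. The second unknown vanishes on $\Gamma_{\rm s}$. The coefficients are smooth functions of $(p,v,p^\sharp)$, and no derivative of $p^\sharp$ occurs. Start from (6.6). Each application of the Schauder estimates on the rescaled discs gains one derivative for $(p,v)$, and hence for $p^\sharp$. This proves smoothness and (6.1). The same bounds hold for $j$.

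Where $y_2\ge cy_1$, estimate (6.3) follows from (6.6). Near the wedge, write (6.4) as a uniformly elliptic equation
$$
\operatorname{div}\mathcal A(\nabla\Phi_2,p^\sharp(y_2))=0 .
$$
It has no explicit dependence on $y_1$, so we may take difference quotients in $y_1$. For $v=\partial_1\Phi_2$ this gives
$$
\operatorname{div}(\mathcal A'\nabla v)=0,\qquad \operatorname{div}(\mathcal A'\nabla\partial_1v)=-\operatorname{div}\mathcal A''(\nabla v,\nabla v),
$$
where primes denote derivatives in $\nabla\Phi_2$. The coefficients are $C^\delta$, and the Dirichlet data are $\varepsilon f$ and $\varepsilon f'$.

Apply the $C^{1,\delta}$ estimates for divergence-form equations [16, §8.11] on half-discs of radius comparable to $y_1$. Since $|v|\le Cy_1^\alpha$, they give $|\nabla\partial_1v|\le Cy_1^{\alpha-2}$. Integrating in $y_2$ proves (6.3). ∎

## 7. Instability: Proofs of Theorem 2.1(ii) and Theorem 2.2

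### 7.1. Passage to the linearized equations

**Lemma 7.1.** *Let $(\bar U,\bar s)$ be a planar solution as in Definition 2.2, smooth up to the shock away from the wedge and the exit. Suppose that $K(k)<K_0$. Then there are complex functions $V(x_1,x_2)$ and $\psi(x_1)$, with $|V|\le2K_0$ and $|\psi|\le2K_0(1+x_1)$, such that $Ve^{ikx_3}$ solves the Euler equations linearized at $\bar U$ in the sense of distributions. On the shock, $V$ has a weak-$*$ trace which satisfies*
$$
V+\psi\,\partial_{x_2}\bar U=\mathcal R_U\big(V^-+\psi\,\partial_{x_2}\bar U^-\big)+\mathcal R_\nu(\psi',0,ik\psi),\qquad V^-=(0,0,\bar\rho^-). \tag{7.1}
$$

*Proof.* Let $\tilde V$ and $\tilde\psi$ be weak-$*$ limits of $(U_\eta-\bar U)/\eta$ and $(s_\eta-\bar s)/\eta$. Put $\tilde V=V^-\cos kx_3$ ahead of the shock. The perturbed and unperturbed flows are weak solutions across their shocks. Subtract their equations and divide by $\eta$.

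The quadratic remainders vanish in the limit. In the thin region between the two shocks, the difference of the fluxes is $\pm[\mathsf F_i]+o(1)$, where brackets denote the jump of the unperturbed flow. Hence
$$
\sum_i\partial_{x_i}\Big(\mathsf F_i'\tilde V+[\mathsf F_i]\,\tilde\psi\,\boldsymbol\delta(x_2-\bar s)\Big)=0,
$$
where $\boldsymbol\delta$ is the Dirac measure.

The shock is noncharacteristic. So $\tilde V$ is weak-$*$ continuous in the transversal variable and has a trace. The singular part of the last identity is
$$
[(\bar s'\mathsf F_1'-\mathsf F_2')\tilde V]+\partial_{x_1}([\mathsf F_1]\tilde\psi)+[\mathsf F_3]\partial_{x_3}\tilde\psi=0 .
$$
The unperturbed equations give $\frac d{dx_1}[\mathsf F_1]=[\bar s'\partial_{x_2}\mathsf F_1-\partial_{x_2}\mathsf F_2]$. Thus this relation is exactly the linearized Rankine–Hugoniot condition.

Finally, apply $R^{-1}\int_{-R}^Re^{-ikx_3}(\cdot)\,dx_3$ and take a weak-$*$ limit as $R\to\infty$. ∎

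We need one property of $\mathcal R_UV^-$ at the background. Denote its pressure and flow-angle components by $\dot p_0$ and $\dot\theta_0$. With the normal fixed, $u_t$ does not vary, so $\dot\theta_0=-u_t\dot u_n^+$. We also have $p^+=p^-+\rho^-u_n^-(u_n^--u_n^+)$, and in our units $\rho^-u_n^-=u_n^+=\sigma u_t$. Hence $\dot p_0/\sigma=u_t(u_n^--u_n^+-\dot u_n^+)$, and
$$
\dot\theta_0-\dot p_0/\sigma=-u_t(u_n^--u_n^+)=-b\ne0 . \tag{7.2}
$$

Next we choose variables for the interior equations. Let $\hat u=u/|u|$ and $m=\rho|u|^2$. Then $m$ and $M$ are functions of $(p,P)$, with $m_P>0$. The Euler equations give
$$
m\,\hat u\cdot\nabla\hat u+\nabla p-(\hat u\cdot\nabla p)\hat u=0,\qquad m\operatorname{div}\hat u=(1-M^2)\,\hat u\cdot\nabla p,\qquad \hat u\cdot\nabla P=0 .
$$
Let $\bar\theta$ be the flow angle of $\bar U$. Let $\partial_s$ and $\partial_n$ be the derivatives along $(\cos\bar\theta,\sin\bar\theta)$ and $(-\sin\bar\theta,\cos\bar\theta)$. Denote by $\dot p,\dot\theta,\dot P$ the components of $V$, and put $q=i\dot u_3/|\bar u|$. Using $m\partial_n\bar\theta=(1-M^2)\partial_s\bar p$, we obtain
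$$
\begin{aligned}
&\partial_s\dot P+\dot\theta\,\partial_n\bar P=0,\\
&m\partial_s\dot\theta+\partial_n\dot p-M^2\dot\theta\,\partial_s\bar p+(m_P\dot P+m_p\dot p)\partial_s\bar\theta=0,\\
&m\partial_sq-k\dot p-q\,\partial_s\bar p=0,\\
&m(\partial_n\dot\theta+kq)-(1-M^2)\partial_s\dot p=\mathsf r\cdot(\dot p,\dot\theta,\dot P).
\end{aligned} \tag{7.3}
$$
The vector $\mathsf r$ is linear in $\nabla(\bar p,\bar\theta)$, with coefficients smooth in $\bar U$.

### 7.2. Proof of Theorem 2.1(ii)

Fix a solution from Proposition 6.1 and a positive integer $N$. Constants may depend on both. Suppose that $K(k)<k^N$ for arbitrarily large $k$, and take $(V,\psi)$ from Lemma 7.1. Put
$$
h=k^{-1/25},\qquad \ell=\tfrac25,\qquad t=y_1-y_2/\sigma,\qquad y=y_2 .
$$
We work in the stream tube $\{0\le t\le\ell,\ |y-h|<h^8\}$, whose end $t=0$ lies on the shock. We derive a contradiction in four steps.

**1. Slow and fast variables.** In these coordinates,
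$$
\partial_s=\cos\bar\theta\,\partial_t,\qquad \partial_n=n_1\partial_t+n_2\partial_y,\qquad n_2=\bar\rho|\bar u|/j,\qquad n_1=-\sin\bar\theta-n_2/\sigma .
$$
Define
$$
\xi=-\frac{\dot P}{\bar P'(h)},\qquad \Theta=\bar p^{-1/\gamma}\Big(\dot\theta+\frac{n_1\dot p}{m\cos\bar\theta}\Big),\qquad Y_\pm=\sqrt{a_2}\,\dot p\pm\sqrt{a_1}\,q,
$$
where
$$
a_1=\frac{m\cos\bar\theta}{n_1^2+(1-M^2)\cos^2\bar\theta},\qquad a_2=\frac1{m\cos\bar\theta}.
$$
Put $Z=(\xi,\Theta)$, $Y=(Y_+,Y_-)$ and $\lambda=\sqrt{a_1a_2}\ge c>0$.

We write $\mathcal O(\varphi)$ for a linear combination of the components of $\varphi$ and $\partial_y\varphi$, with coefficients satisfying $|\partial_y^n(\cdot)|\le C_nh^{-2-n}$.

The first two equations of (7.3) give equations for $Z$. Use the second to eliminate $\partial_t\dot\theta$ from the fourth. The last two then become $\partial_t\dot p=ka_1q+\mathcal O(Z,Y)$ and $\partial_tq=ka_2\dot p+\mathcal O(Y)$. By (6.1) and (6.2), we arrive at
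$$
\partial_tZ=\mathbb AZ+\mathcal O(Y),\qquad \partial_tY_\pm=\pm k\lambda Y_\pm+\mathcal O(Z,Y),\qquad \mathbb A=\begin{pmatrix}0&c_1\\Q&0\end{pmatrix}, \tag{7.4}
$$
with
$$
c_1=\frac{n_2\bar p^{1/\gamma}\bar P'(y)}{\bar P'(h)\cos\bar\theta},\qquad Q=\frac{m_P\cos^2\bar\theta}{m\,\bar p^{1/\gamma}}\,\bar P'(h)\,\partial_t\bar v,\qquad |\partial_y^n\mathbb A|\le C_nh^{-2-n}.
$$

At $t=0$, condition (7.1) reads
$$
q=b_1k\psi,\qquad \dot p=\dot p_0(y)+\mathcal O(\psi),\qquad Z=Z_0(y)+\mathcal O(\psi). \tag{7.5}
$$
Here $b_1\ge c>0$, and the $n$-th derivatives of $b_1,\dot p_0,Z_0$ are bounded by $C_nh^{-n}$. By (6.2) and (7.2),
$$
\xi_0(h)=O(h^{1-\alpha}),\qquad \Theta_0(h)\to-b\,p_0^{-1/\gamma}\quad\text{as }h\to0 .
$$
Changing the signs of all perturbations, we may assume that $\Theta_0(h)\ge c>0$.

**2. Growth on the central streamline.** Let $\mathbb G(t,t')$ be the propagator of $Z'=\mathbb A(t,h)Z$, and put $Z^*=(\xi^*,\Theta^*)=\mathbb G(t,0)Z_0(h)$. We claim that there is a nondecreasing function $\Lambda(t)$, with $\Lambda(0)=1$, such that
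$$
\begin{gathered}
|\mathbb G(t,t')|\le Ch^{-2}\frac{\Lambda(t)}{\Lambda(t')}\quad(t'\le t),\qquad \frac{\Lambda'}\Lambda\le Ch^{-1/2},\\
\xi^*(\ell)\ge c\Lambda(\ell),\qquad \Lambda(\ell)\ge\exp\big(ch^{-(1-\alpha)/2}\big).
\end{gathered} \tag{7.6}
$$
On $y=h$, the function $c_1$ is bounded above and below by positive constants. Write $x=t+h/\sigma$ and $t_1=\frac1{10}$.

On $[0,t_1]$ the wedge is flat, so (6.2) and (6.3) give $|Q|\le Ch^\alpha x^{\alpha-2}$. Every solution on $[t',t_1]$ satisfies $|\xi|\le|\xi(t')|+Cx\sup|\Theta|$. Therefore
$$
\sup|\Theta-\Theta(t')|\le Ch^{2\alpha-1}|\xi(t')|+Ch^\alpha\sup|\Theta| .
$$
It follows that $|\mathbb G|\le Ch^{-1}$ on this interval, and that $\Theta^*=\Theta_0(h)+O(h^\alpha)$. Thus $\xi^*(t_1)$ and $\Theta^*(t_1)$ lie between positive constants.

On $[t_1,\ell]$ we have $-Ch^\alpha\le Q\le Ch^{\alpha-1}$, and on $[\frac14,\ell]$ we have $Q\ge ch^{\alpha-1}$. The ratio $R=\Theta^*/\xi^*$ solves $R'=Q-c_1R^2$. Comparison with Riccati equations with constant coefficients gives
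$$
c\le R\le Ch^{-1/2}\ \text{ on }[t_1,\ell],\qquad R\ge ch^{-(1-\alpha)/2}\ \text{ on }[\tfrac13,\ell].
$$
Set $\Lambda=1$ on $[0,t_1]$ and $\Lambda=\xi^*/\xi^*(t_1)$ on $[t_1,\ell]$. Since $(\log\xi^*)'=c_1R$, the last three statements of (7.6) follow.

For any other solution on $[t_1,\ell]$, the Wronskian $\mathsf w=\xi^*\Theta-\Theta^*\xi$ is constant, and
$$
(\xi/\xi^*)'=c_1\mathsf w/(\xi^*)^2,\qquad \Theta=R\xi+\mathsf w/\xi^* .
$$
As $\xi^*$ is increasing, this gives $|\mathbb G(t,t')|\le Ch^{-1}\Lambda(t)/\Lambda(t')$ for $t_1\le t'\le t$. Combining the two intervals proves (7.6).

**3. Estimates in negative norms.** Only an $L^\infty$ bound is known for $V$, so we test it against smooth functions of $y$. For a distribution $\varphi$ on $\{|y-h|<h^8\}$, define
$$
\|\varphi\|_n=\sup\big\{h^{-8}|\langle\varphi,\chi\rangle|:\ \chi\in C_c^\infty,\ h^{8l}|\chi^{(l)}|\le1\text{ for }0\le l\le n\big\}.
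$$
These norms decrease with $n$. By the Leibniz rule,
$$
\|\mathcal O(\varphi)\|_{n+1}\le C_nh^{-10}\|\varphi\|_n,\qquad \|(\mathbb A(t,\cdot)-\mathbb A(t,h))\varphi\|_n\le C_nh^5\|\varphi\|_n . \tag{7.7}
$$
Multiplication by a smooth function of $(\bar U,j)$ has norm at most $C_n$. For $t'\le t$, multiplication by $\exp(-k\int_{t'}^t\lambda)$ has norm at most $C_ne^{-ck(t-t')}$.

Put
$$
|||\varphi|||_n=\sup_{0\le t\le\ell}\frac{\|\varphi(t)\|_n}{\Lambda(t)},\qquad E_n=1+|||Z|||_n+|||Y|||_n+k\|\psi\|_n .
$$
By Lemma 7.1, $E_0\le Ck^{N+1}$. Note that $k^{-1}h^{-10}=h^{15}$.

Integrate the equation for $Y_+$ backward from $t=\ell$. Since $\Lambda'/\Lambda\ll k$,
$$
|||Y_+|||_{n+1}\le C_n\big(h^{15}E_n+k^N/\Lambda(\ell)\big)\le C_nh^{15}E_n .
$$
The last inequality follows from (7.6). This is why no exit condition is needed.

At $t=0$, conditions (7.5) give $\sqrt{a_1}\,b_1k\psi=Y_+-\sqrt{a_2}\,\dot p_0+\mathcal O(\psi)$. Consequently,
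$$
k\|\psi\|_{n+1}+\|Y_-(0)\|_{n+1}\le C_n(1+h^{15}E_n),\qquad \|Z(0)-Z_0(h)\|_{n+1}\le C_n(h^7+h^{15}E_n).
$$
Now integrate the equation for $Y_-$ forward. We obtain $\|Y(t)\|_{n+1}\le C_n(e^{-ckt}+h^{15}E_n)\Lambda(t)$, and hence
$$
\int_0^\ell\frac{\|Y(t)\|_{n+1}}{\Lambda(t)}\,dt\le C_nh^{15}E_n .
$$

Finally, apply Duhamel's formula with $\mathbb G$ to $Z-Z^*$. With $\mathsf e=|||Z-Z^*|||_{n+2}$, estimates (7.6) and (7.7) give
$$
\mathsf e\le C_nh^{-2}\big(h^7+h^5E_n+h^5(\mathsf e+h^{-2})\big).
$$
For small $h$, we conclude that
$$
|||Z-Z^*|||_{n+2}\le C_n(h+h^3E_n),\qquad E_{n+2}\le C_n(h^{-2}+h^3E_n). \tag{7.8}
$$

**4. Conclusion.** Fix an integer $l$ with $3l\ge25(N+1)$. Iterating the second inequality in (7.8) gives $E_{2l}\le Ch^{-2}$. The first then gives $|||Z-Z^*|||_{2l+2}\le Ch$.

The norm $\|1\|_{2l+2}$ is a positive constant independent of $h$. Hence, for small $h$,
$$
\|\xi(\ell)\|_{2l+2}\ge(c-Ch)\Lambda(\ell)\ge\tfrac c2\exp\big(ch^{-(1-\alpha)/2}\big).
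$$
By Lemma 7.1, however, the left side is at most $Ck^N=Ch^{-25N}$. This is impossible for large $k$. Thus $K(k)\ge k^N$ for all large $k$. Since $N$ is arbitrary, Theorem 2.1(ii) follows. ∎

### 7.3. Proof of Theorem 2.2

Let $\Psi$ be the stream function of the background flow, so that $\Psi=x_2$ behind the shock. Put $\chi=1+\varepsilon\tanh\Psi$. By the substitution principle [24],
$$
\bar U^\pm=(\chi u_0^\pm,\ p_0^\pm,\ \chi^{-2}\rho_0^\pm),\qquad \bar s=\sigma x_1
$$
is an attached solution with parallel incoming flow. This is also immediate from (2.1). It has the same pressure, flow direction and Mach number as the background, while $\bar B'(x_2)>0$ behind the shock.

Suppose that $K(k)<\infty$ for some $k>0$, and take $(V,\psi)$ from Lemma 7.1. Equations (7.3) and the transport of $B$ give
$$
\partial_1\dot\theta+\partial_2\dot p=0,\qquad \partial_1\dot v_3+ik\dot p=0,\qquad \partial_2\dot\theta+ik\dot v_3=\beta^2\partial_1\dot p,\qquad \partial_1\dot B+\bar B'\dot\theta=0 .
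$$
Average these equations over $R<x_1<2R$, and let $R\to\infty$. Since $V$ is bounded, the last equation shows that the average of $\dot\theta$ tends to zero as a distribution in $x_2>0$. The third equation shows the same for $\dot v_3$. By the first two, $\varpi=\partial_2\dot v_3-ik\dot\theta$ is independent of $x_1$. Therefore $\varpi=0$.

The pressure and flow direction behind a shock depend on the upstream state only through its pressure, direction and Mach number. Thus (7.1) and (2.2) give
$$
\dot p=a\psi'+\dot p_0,\qquad \dot\theta=\kappa a\psi'+\dot\theta_0,\qquad \dot v_3=-ikb\psi\qquad\text{on the shock}.
$$
Insert these relations in (4.6), which holds in the sense of distributions with $F=0$. By (7.2),
$$
0=\sigma\varpi=ik\big((a-\sigma\kappa a-b)\psi'+\sigma b\big).
$$
Since $\sigma b\neq0$, the coefficient of $\psi'$ is nonzero and $\psi'$ is a nonzero constant. Then $\dot v_3=-ikb\psi$ is unbounded along the shock, contrary to Lemma 7.1. Hence $K(k)=\infty$. ∎
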